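\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}

\title{Hodge numbers and log resolutions in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\renewcommand{\AA}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\Zz}{\mathbb Z_{\ge 0}}
\newcommand{\cO}{\mathscr O}
\newcommand{\cT}{\mathscr T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\Chow}{\mathrm{Chow}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}

\numberwithin{equation}{section}

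\begin{document}

\begin{abstract}
We prove the change of variables formula for Hodge numbers along a log
resolution, in every characteristic and every dimension
(Theorem \ref{thm-main}). Hence smooth projective varieties which are
$K$-equivalent through a log resolution have equal Hodge numbers.
\end{abstract}

\maketitle

\section*{Introduction}

Two birational smooth projective varieties $X$ and $X'$ are
\textit{$K$-equivalent} if $K_{Z/X}=K_{Z/X'}$ on a normal projective model
$Z$ dominating both. Birational Calabi--Yau varieties are the basic example.
Over the complex numbers, Kontsevich \cite{Kon} showed by motivic
integration that $X$ and $X'$ have equal Hodge numbers
$h^{i,j}=\dim H^j(\Omega^i)$; see also \cite{DL}. In characteristic $p$ his
argument breaks down, even if $Z$ is smooth and $K_{Z/X}$ has simple normal
crossing (SNC) support. It needs additive Hodge numbers for all varieties,
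and the usual constructions of these rest on mixed Hodge theory or on
resolution of singularities in all dimensions \cite{GS}. The substitute
coming from alterations \cite{Bon2} inverts $p$, so it does not see Hodge
numbers.

In characteristic $p$, Chatzistamatiou and R\"ulling \cite{CR} proved that
$h^{0,j}$ is a birational invariant. Recently Annala, Satriano and Sundbo
\cite[Thm.\ A.1]{ASS} obtained the equality of all Hodge numbers for
birational Calabi--Yau varieties of dimension at most four. We prove it for
$K$-equivalent varieties of any dimension, provided that $Z$ can be chosen
smooth with $K_{Z/X}$ of SNC support. We also show that the stringy
$E$-function of a pair on a smooth projective variety is the same for any two
log resolutions, whether or not a third one dominates them. We use no weak
factorization, no lifting to characteristic zero, and no resolution besides
the given one. We do not remove the hypothesis on $Z$, so the question for a
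$K$-equivalence with no known log resolution is not settled here.

Our tool is the category of integral motives generated by smooth projective
varieties, on which Hodge numbers make sense by a theorem of Bondarko
\cite{Bon}. Categories of this kind are used at the characteristic in
\cite{AP} and \cite{ASS}, and Voevodsky motives were brought into motivic
integration by Zargar \cite{Zar}. The difficulty is the error term of the
motivic integral, a singular locus of jets for which no resolution is
available. We show that its motive is a direct summand of one built from the
given log resolution.


\section{Motives and jet schemes}

This section collects the background. Let $k$ be an algebraically closed
field of arbitrary characteristic. By an \textit{affine bundle} we mean a
Zariski locally trivial fibration in affine spaces. Locally closed subsets
are given the reduced structure.

\subsection{Integral motives}

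Let $\DM$ be Voevodsky's triangulated category of effective geometric motives
over $k$ with coefficients in $\ZZ$ \cite{Voe}. We write $M(V)$ for the
motive of a smooth scheme $V$, and $M\{c\}$ for $M(c)[2c]$. The following
facts do not depend on resolution of singularities.
\begin{itemize}
\item[(M1)] An affine bundle over a smooth scheme induces an isomorphism of
motives.
\item[(M2)] If $S$ is a smooth closed subscheme of pure codimension $c$ in a
smooth scheme $V$, then the cone of $M(V\setminus S)\to M(V)$ is
$M(S)\{c\}$ \cite[Prop.\ 3.5.4]{Voe}.
\item[(M3)] The category $\Chow$ of effective integral Chow motives is a full
subcategory of $\DM$, and $\Hom(P,P'[n])=0$ for $P,P'\in\Chow$ and $n>0$
\cite[\S 6.7]{BV}.
\item[(M4)] For smooth $V$ and $S$, we have $\Hom(M(V),M(S)\{c\}[n])=0$
whenever $c+n>\dim V$.
\end{itemize}
To see (M4), note that $M(S)(c)[c]$ is a direct summand of $M(S')$, where
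$S'=S\times\GG_m^c$. By \cite[\S 3.2]{Voe}, $\Hom(M(V),M(S')[i])$ is the
$i$-th Nisnevich hypercohomology of $V$ with coefficients in a complex
concentrated in degrees $\le 0$. So it vanishes for $i>\dim V$.

A closed subset has a finite filtration by closed subsets with smooth
equidimensional differences. Therefore (M2) and the octahedral axiom give:
\begin{itemize}
\item[(M5)] If $B$ is any closed subset of codimension $\ge c$ in a smooth
scheme $V$, then the cone of $M(V\setminus B)\to M(V)$ is a finite iterated
extension of objects $M(S)\{c'\}$ with $S$ smooth and $c'\ge c$.
\end{itemize}

For $c\ge0$, let $\cT_c$ be the strictly full triangulated subcategory of
$\DM$ generated by the objects $P\{c\}$ with $P\in\Chow$. Put $\cT:=\cT_0$.
Bondarko \cite[Thm.\ 4.3.2, Lem.\ 5.2.1, Thm.\ 5.3.1]{Bon} proved the
following. Let $\mathscr H$ be an idempotent complete full additive
subcategory of a triangulated category such that
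$\Hom(\mathscr H,\mathscr H[n])=0$ for $n>0$. Then the triangulated
subcategory generated by $\mathscr H$ is idempotent complete, and its
Grothendieck group is that of the additive category $\mathscr H$.

Twisting is fully faithful on Chow motives, so by (M3) this applies to
$\mathscr H=\Chow\{c\}$. We obtain:
\begin{itemize}
\item[(M6)] Each $\cT_c$ is closed under direct summands in $\DM$, and
$K_0(\cT)=K_0(\Chow)$.
\end{itemize}
Let $\LL\in K_0(\Chow)$ be the class of $\ZZ\{1\}$. If $M(V)\in\cT$, we write
$[V]$ for its class. Thus $[\AA^1]=1$ and $[\GG_m]=1-\LL$.

\begin{defn}
A \textit{bounded invariant} is a homomorphism $h$ from the additive group of
$K_0(\Chow)$ to an abelian group which vanishes on $\LL^cK_0(\Chow)$ for some
$c$.
\end{defn}

Such an $h$ is defined on the objects of $\cT$, is additive in triangles, and
vanishes on $\cT_c$. It can also be applied termwise to a power series in
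$\LL$ with coefficients in $K_0(\Chow)$.

Integral Chow correspondences act on Hodge cohomology in every characteristic
\cite{CR}. Hence $h^{i,j}(P)$ is defined for $P\in\Chow$, as the rank of a
projector. The K\"unneth formula gives $h^{i,j}(P\{1\})=h^{i-1,j-1}(P)$. So
each $h^{i,j}$ is a bounded invariant, and the Hodge polynomial
\[
 H:=\sum_{i,j}h^{i,j}u^iv^j
\]
satisfies $H(\LL\alpha)=uv\,H(\alpha)$.

\subsection{Jet schemes and contact loci}

For a scheme $V$ of finite type, let $J_m(V)$ be the scheme of morphisms
$\Spec k[t]/(t^{m+1})\to V$. If $V$ is smooth, then the truncations
$J_m(V)\to J_n(V)$ are affine bundles, and every jet extends to an arc
$\Spec k[[t]]\to V$. We write $\ord_\gamma\fa$ for the order of an ideal
sheaf $\fa$ along a jet or an arc $\gamma$. It is $\infty$ if $\fa$ pulls
back to zero.

Let $Z$ be a smooth projective variety and $\sum_{i\in I}E_i$ an SNC divisor
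on it. For $J\subset I$, put
\[
 E_J:=\bigcap_{i\in J}E_i,\qquad
 E_J^\circ:=E_J\setminus\bigcup_{i\notin J}E_i ,
\]
with $E_\emptyset=Z$. For $\nu\in(\Zz)^I$ and $m\ge\max\nu_i$, let
$E^\nu_m\subset J_m(Z)$ be the locus of jets having order exactly $\nu_i$
along $E_i$ for every $i$.

\begin{lem}\label{lem-snc}
Put $J:=\{i\mid\nu_i>0\}$. Then $E_m^\nu$ is smooth of pure codimension
$\sum\nu_i$, its motive lies in $\cT$, and
\[
 [E^\nu_m]=(1-\LL)^{|J|}\sum_{J\subset J'\subset I}
 (-\LL)^{|J'\setminus J|}[E_{J'}].
\]
\end{lem}

\begin{proof}
Send a jet to its base point and to the leading coefficients of local
equations of the $E_i$, $i\in J$. This maps $E^\nu_m$ to the fiber product
over $E_J^\circ$ of the punctured normal bundles of these $E_i$. In \'etale
coordinates adapted to the divisor, one sees that this map is an affine
bundle and that the codimension is $\sum\nu_i$.

Remove the divisors $E_i$, $i\notin J$, from $E_J$ one at a time. By (M2) and
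induction on their number, $M(E_J^\circ)\in\cT$, and $[E_J^\circ]$ is the sum
over $J'$ above. By (M1) and (M2), passing to the complement of the zero
section of a line bundle keeps the motive in $\cT$ and multiplies its class
by $1-\LL$.
\end{proof}


\section{Main theorem}

Let $X$ be a smooth projective variety of dimension $d\ge1$. Let
$Y\subsetneq X$ be a closed subscheme, possibly empty, with ideal sheaf
$\fb$.

\begin{defn}
A \textit{log resolution} of $(X,Y)$ is a birational morphism $f:Z\to X$ from
a smooth projective variety such that
\[
 K_{Z/X}=\sum_{i\in I}a_iE_i,\qquad
 \fb\cO_Z=\cO_Z\Bigl(-\sum_{i\in I}b_iE_i\Bigr)
\]
for an SNC divisor $\sum_{i\in I}E_i$.
\end{defn}

We fix one, and discard the indices with $a_i=b_i=0$. The morphism $f$ is the
blow-up of an ideal sheaf $\fa$ such that
\[
 \fa\cO_Z=\cO_Z\Bigl(-\sum_{i\in I}N_iE_i\Bigr),\qquad N_i\ge1
 \text{ for all }i\in I .
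\]
Indeed, take an effective ample divisor $G$ on $Z$ containing no $E_i$. Then
$F:=f^*f_*G-G$ is effective and exceptional, and $-F$ is $f$-ample. For $l$
large and divisible, $f$ is the blow-up of $\fc:=f_*\cO_Z(-lF)$, and
$\fc\cO_Z=\cO_Z(-lF)$. In particular $f$ is an open immersion outside $F$, so
$F$ and $K_{Z/X}$ have the same support. We take $\fa:=\fb\fc$.

For $\nu\in(\Zz)^I$, put
\[
 N(\nu):=\sum N_i\nu_i,\quad B(\nu):=\sum b_i\nu_i,\quad
 e(\nu):=\sum a_i\nu_i,\quad A(\nu):=\sum(a_i+1)\nu_i .
\]
For $m\ge r$, let $C^r_m\subset J_m(X)$ be the locally closed subset where
$\ord\fa=r$. Over the complex numbers, decompositions like the next one
appear in \cite{ELM} and \cite{BFLN}. We need the motives of the pieces, so
the piecewise description of \cite[Lem.\ 3.4]{DL} is not enough.

\begin{lem}\label{lem-strata}
Fix $r\ge0$. For all sufficiently large $m$, the locus $C^r_m$ is the
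disjoint union of open and closed subsets $S^\nu_m$, indexed by the $\nu$
with $N(\nu)=r$, with the following properties.
\begin{enumerate}
\item $S^\nu_m$ is smooth, of pure codimension $A(\nu)$ in $J_m(X)$.
\item $M(S^\nu_m)\cong M(E^\nu_m)$.
\item $\ord\fb=B(\nu)$ on $S^\nu_m$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $m\ge3r$ such that $m\ge r+e(\nu)$ for each of the finitely many $\nu$
with $N(\nu)=r$. Write $f_m$ for the map $J_m(Z)\to J_m(X)$.

We first lift jets in families. Let $\Spec R\subset C^r_m$ be an affine open
subset lying over an affine open subset $U\subset X$, and let
$\fa|_U=(g_0,\dots,g_s)$. Since $X$ is smooth, the tautological jet extends
to a morphism $\gamma:\Spec R[[t]]\to U$. The ring $R$ is reduced, so every
$g_j(\gamma)$ is divisible by $t^r$, and the coefficients of $t^r$ generate
the unit ideal of $R$. Thus $\fa$ pulls back to $(t^r)$, and $\gamma$ lifts
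uniquely to the blow-up. In $U\times\PP^s$, the lift is
\[
 \tilde\gamma=\bigl(\gamma,\,[t^{-r}g_0(\gamma):\dots:t^{-r}g_s(\gamma)]\bigr).
\]
Modulo $t^{m-r+1}$ it depends only on $\gamma$ modulo $t^{m+1}$. These
truncated lifts therefore glue to a morphism
\[
 \lambda:C^r_m\to J_{m-r}(Z).
\]

Put $S^\nu_m:=\lambda^{-1}(E^\nu_{m-r})$. A jet lies in $S^\nu_m$ exactly
when one, or equivalently every, arc extending it lifts to an arc with orders
$\nu_i$ along the $E_i$. This gives (3), and shows that the $S^\nu_m$ with
$N(\nu)=r$ partition $C^r_m$. The orders $\nu_i$ are upper semicontinuous on
$C^r_m$, and $\sum N_i\nu_i$ is constant with all $N_i>0$. So they are
locally constant, and each $S^\nu_m$ is open and closed in $C^r_m$.

The map $f_m$ sends $E^\nu_m$ to $S^\nu_m$. If $\Spec R\subset S^\nu_m$, then
$\tilde\gamma$ modulo $t^{m+1}$ is a section $\sigma$ of this map over
$\Spec R$. Hence $S^\nu_m$ is locally a retract of a smooth scheme, and so it
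is smooth.

Let $\delta$ be a closed point in the image of $\sigma$. The differential of
$E^\nu_m\to S^\nu_m$ is surjective at $\delta$. The differential of $f_m$ on
the whole tangent space $T_\delta J_m(Z)\cong(k[t]/(t^{m+1}))^d$ is the
reduction of the Jacobian matrix of $f$ along an arc extending $\delta$. The
determinant of this matrix has order $e(\nu)$. By the Smith normal form, the
kernel of the differential has dimension $e(\nu)$ and consists of vectors
divisible by $t^{m+1-e(\nu)}$, hence by $t^{r+1}$. Such vectors are tangent
to $E^\nu_m$, since $E^\nu_m$ is the preimage of $E^\nu_r$. Therefore the
local dimension of $S^\nu_m$ is $\dim E^\nu_m-e(\nu)$ everywhere, and (1)
follows from Lemma \ref{lem-snc}.

Finally, consider
\[
 E^\nu_m\xrightarrow{\ f_m\ }S^\nu_m\xrightarrow{\ \lambda\ }
 E^\nu_{m-r}\xrightarrow{\ f_{m-r}\ }S^\nu_{m-r}.
\]
The last term is defined and smooth by the same construction, as $m-r\ge2r$.
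The composite of two consecutive arrows is a truncation, and its source is
the full preimage of its target. So both composites are affine bundles and
induce isomorphisms of motives. Then $M(\lambda)$ has a left and a right
inverse, and all three arrows induce isomorphisms. This proves (2).
\end{proof}

\begin{thm}\label{thm-main}
Let $f:Z\to X$ be a log resolution of $(X,Y)$. For every $n\ge0$, the motive
of $W_n:=J_n(X)\setminus J_n(Y)$ lies in $\cT$. For every bounded invariant
$h$, we have
\begin{equation}\label{eq-main}
 (1-T)\sum_{n\ge0}h([W_n])\,T^n=
 h\left(\sum_{J\subset I}[E_J]\prod_{i\in J}
 \frac{\LL^{a_i+1}T^{b_i}-\LL}{1-\LL^{a_i+1}T^{b_i}}\right),
\end{equation}
where the fractions are expanded as power series in $\LL$ and $T$.
\end{thm}

\begin{proof}
Fix $n$, and fix $c$ such that $h$ vanishes on $\cT_c$. For
$m\ge\max\{n,r\}$, define open subsets of $J_m(X)$ by
\[
 W(m):=\{\gamma\mid\ord_\gamma\fb\le n\},\qquad
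 V_r(m):=\{\gamma\in W(m)\mid\ord_\gamma\fa\le r\}.
\]
They are preimages of the corresponding subsets at lower levels. By (M1),
$M(W(m))\cong M(W_n)$, and the morphism $M(V_r(m))\to M(W(m))$ is independent
of $m$ up to isomorphism. We write it as $M(V_r)\to M(W_n)$ and denote its
cone by $Q_r$.

By Lemma \ref{lem-strata}, for large $m$ the closed subset
$V_r(m)\setminus V_{r-1}(m)$ of $V_r(m)$ is the disjoint union of the smooth
closed subsets $S^\nu_m$ with $N(\nu)=r$ and $B(\nu)\le n$. Here $V_{-1}$ is
empty. We omit the index $m$ from $E^\nu_m$ when only its motive matters. By
(M2), the cone of $M(V_{r-1})\to M(V_r)$ is
\begin{equation}\label{eq-cone}
 \bigoplus_{N(\nu)=r,\ B(\nu)\le n}M(E^\nu)\{A(\nu)\}.
\end{equation}
By Lemma \ref{lem-snc}, it follows that $M(V_r)\in\cT$ and
\begin{equation}\label{eq-partial}
 [V_r]=\sum_{N(\nu)\le r,\ B(\nu)\le n}[E^\nu]\,\LL^{A(\nu)} .
\end{equation}

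Now fix $r\ge n$ such that $r\ge cN_i$ for all $i$. Then $N(\nu)>r$ implies
$A(\nu)\ge c$. We claim that $Q_r\in\cT_c$.

Taking $m=r$, we see that $Q_r$ is the cone of a morphism between motives of
smooth schemes of dimension at most $(r+1)d$. By (M4),
\begin{equation}\label{eq-vanish}
 \Hom(Q_r,M(S)\{c'\})=0\quad\text{for $S$ smooth and }c'>(r+1)d+1 .
\end{equation}
By Lemma \ref{lem-codim} below, there is $r'>r$ such that, for $m\ge r'$, the
complement of $V_{r'}(m)$ in $W(m)$ has codimension greater than $(r+1)d+1$.
Then (M5) and (\ref{eq-vanish}) give $\Hom(Q_r,Q_{r'})=0$.

Let $P$ be the cone of $M(V_r)\to M(V_{r'})$. The octahedral axiom gives a
distinguished triangle
\[
 P\longrightarrow Q_r\longrightarrow Q_{r'}\longrightarrow P[1].
\]
Its middle arrow is zero, so $Q_r$ is a direct summand of $P$. By
(\ref{eq-cone}), $P$ is a finite iterated extension of objects
$M(E^\nu)\{A(\nu)\}$ with $N(\nu)>r$. They lie in $\cT_c$ by Lemma
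\ref{lem-snc} and the choice of $r$. Hence $P\in\cT_c$, and (M6) proves the
claim.

Since $M(V_r)$ and $Q_r$ lie in $\cT$, so does $M(W_n)$. Moreover $h$
vanishes on $Q_r$, and on $[E^\nu]\LL^{A(\nu)}$ when $N(\nu)>r$. So
(\ref{eq-partial}) gives
\[
 h([W_n])=\sum_{B(\nu)\le n}h\bigl([E^\nu]\,\LL^{A(\nu)}\bigr).
\]
Thus the left side of (\ref{eq-main}) is
$h(\sum_\nu[E^\nu]\prod_i y_i^{\nu_i})$, where $y_i:=\LL^{a_i+1}T^{b_i}$.
By Lemma \ref{lem-snc},
\begin{align*}
 \sum_\nu[E^\nu]\prod_i y_i^{\nu_i}
 &=\sum_{J\subset J'\subset I}(-\LL)^{|J'\setminus J|}[E_{J'}]
   \prod_{i\in J}\frac{(1-\LL)y_i}{1-y_i}\\
 &=\sum_{J'\subset I}[E_{J'}]\prod_{i\in J'}
   \Bigl(\frac{(1-\LL)y_i}{1-y_i}-\LL\Bigr)
 =\sum_{J'\subset I}[E_{J'}]\prod_{i\in J'}\frac{y_i-\LL}{1-y_i}.
\end{align*}
This proves (\ref{eq-main}).
\end{proof}

\begin{cor}\label{cor-K}
Let $f:Z\to X$ be a birational morphism of smooth projective varieties such
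that $K_{Z/X}=\sum_{i\in I}a_iE_i$ has SNC support.
\begin{enumerate}
\item The Hodge polynomial of $X$ is
\[
 H(X)=\sum_{J\subset I}H(E_J)\prod_{i\in J}
 \Bigl(\frac{uv-1}{(uv)^{a_i+1}-1}-1\Bigr).
\]
\item Let $f':Z\to X'$ be a birational morphism to a smooth projective
variety with $K_{Z/X'}=K_{Z/X}$. Then $h([X])=h([X'])$ for every bounded
invariant $h$. In particular, for all $i$ and $j$,
\[
 \dim H^j(X,\Omega^i_X)=\dim H^j(X',\Omega^i_{X'}).
\]
\end{enumerate}
\end{cor}

\begin{proof}
Take $Y=\emptyset$. Then all $b_i$ vanish, and $M(W_n)\cong M(X)$ by (M1). So
the left side of (\ref{eq-main}) is $h([X])$. Letting $h$ run over the
$h^{i,j}$ gives (1). The right side depends only on $Z$ and the divisor
$K_{Z/X}$, which gives (2).
\end{proof}

\begin{cor}\label{cor-stringy}
The rational function
\[
 \sum_{J\subset I}H(E_J)\prod_{i\in J}
 \frac{(uv)^{a_i+1}T^{b_i}-uv}{1-(uv)^{a_i+1}T^{b_i}}
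\]
is the same for all log resolutions of $(X,Y)$. So is the stringy
$E$-function \cite{Bat} of a Kawamata log terminal pair $(X,qY)$, computed
from the Hodge numbers of the $E_J$.
\end{cor}

\begin{proof}
By Theorem \ref{thm-main}, its expansion is $(1-T)\sum_nH([W_n])T^n$. The
object $M(W_n)$ of $\cT$ does not depend on $f$. The stringy $E$-function is
obtained by changing the signs of $u$ and $v$ and putting $T=(uv)^{-q}$.
\end{proof}

It remains to prove the standard dimension estimate used above.

\begin{lem}\label{lem-codim}
Let $\fa$ be a nonzero ideal sheaf on $X$, and let $\mu\ge1$ bound its order
at all closed points. For $m\ge r$, the locus $\ord\fa>r$ has codimension at
least $(r+1)/\mu-1$ in $J_m(X)$.
\end{lem}

\begin{proof}
We may take $m=r$. Let $x$ be a closed point where $\fa$ vanishes. By the
Weierstrass preparation theorem, there are formal coordinates
$x_1,\dots,x_d$ at $x$ in which the completion of $\fa$ contains a monic
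polynomial $g$ in $x_1$ of degree at most $\mu$.

Consider the $r$-jets based at $x$ with $\ord\fa>r$. Fix their components
$x_2,\dots,x_d$, and lift these to $tk[[t]]$. Then $g$ factors as
$\prod_j(x_1-\rho_j)$ over an algebraic closure of $k((t))$. If a lift of
$x_1$ to $tk[[t]]$ satisfies $\ord_t g\ge r+1$, then
$\ord_t(x_1-\rho_j)\ge(r+1)/\mu$ for some $j$. So $x_1$ takes at most $\mu$
values modulo $t^{\lceil(r+1)/\mu\rceil}$.

Counting the choices of $x$, of $x_2,\dots,x_d$ and of $x_1$, we find that
the locus has dimension at most
\[
 d+r(d-1)+(r+1)-\frac{r+1}{\mu}=\dim J_r(X)+1-\frac{r+1}{\mu}.\qedhere
\]
\end{proof}

\end{document}
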